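\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\g{\mathfrak{g}}
\newcommand\fk{\mathfrak{k}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fm{\mathfrak{m}}
\newcommand\ff{\mathfrak{f}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fl{\mathfrak{l}}
\newcommand\so{\mathfrak{so}}
\newcommand\su{\mathfrak{su}}
\newcommand\fsp{\mathfrak{sp}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\newi{\sqrt{-1}\,}
\newcommand\quot{/\!\!/}
\newcommand\ip[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
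\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Holonomy and quotients in generalized K\"ahler geometry]
{Holonomy and quotients of Lie groups in generalized K\"ahler geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of Berger type for metric connections with closed
skew torsion. If the holonomy algebra of a compact manifold has no
factor of Riemannian type, then the universal cover is a two-sided
quotient of a Lie group. For steady generalized Ricci solitons, only
five kinds of factor need to be excluded. We determine the generalized
K\"ahler structures on the resulting quotients. As an application, we
construct compact simply connected generalized hyper-K\"ahler manifolds
which are not products of hyper-K\"ahler manifolds and Lie groups.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric $g$ and a closed three-form $H$ determine two
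metric connections $\nabla^\pm$ with torsion $\pm H$. Gates, Hull and
Ro\v{c}ek \cite{GHR} found that the sigma model with target $(M,g,H)$
has $(2,2)$ supersymmetry when each connection preserves a complex
structure, and $(4,4)$ supersymmetry when each preserves a hypercomplex
structure. Gualtieri \cite{Gua} identified the first geometry with
generalized K\"ahler geometry. The second is called generalized
hyper-K\"ahler geometry, and either half of it is called a strong HKT
structure.

Compact examples have always been scarce. Lin and Tolman \cite{LT}
showed that quotients are an efficient source of them, and used
quotients of $\C^N$ to put generalized K\"ahler structures on toric
varieties and Grassmannians. Much less is known about the
\emph{canonical} structures with $H\neq0$, the steady generalized
K\"ahler--Ricci solitons. They have been classified on complex surfaces
\cite{SU,ASU}, but Apostolov, Fu, Streets and Ustinovskiy remark that
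in higher dimensions it is not clear what to conjecture
\cite[Introduction]{AFSU}. Non-flat pluriclosed threefolds with
vanishing Bismut Ricci form were found only recently \cite{ALL}; see
\cite{Bri} for the generalized K\"ahler case. As far as we know, every
compact strong HKT manifold in the literature is locally the product of
a hyper-K\"ahler manifold and a Lie group with its flat connection; see
\cite{BFGV,Wit}.

Behind these questions lies a more basic one: what does reduced
holonomy imply when the torsion is closed? For $H=0$ the answer is
given by the theorems of de Rham and Berger. If $\nabla^+$ is flat,
then $M$ is locally a Lie group \cite{CS}. There is also a theory for
parallel torsion \cite{ClS}, but closed torsion is rarely parallel.

In this paper we answer this question whenever the holonomy is of a
kind that torsion-free geometry cannot explain. Let $G$ be a Lie group
with a bi-invariant metric, and let $K$ act freely and properly on $G$
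by left and right multiplication, so that both sides induce the same
metric on $K$. The quotient $G\quot K$ carries a natural pair $(g,H)$,
which is a steady soliton. Our main result, Theorem~\ref{main}, is the
following converse. \emph{Let $M$ be compact. If no factor of the
holonomy algebra of $\nabla^+$ is the holonomy algebra of an
irreducible Riemannian manifold, then the universal cover of $(M,g,H)$
is some $G\quot K$.} No field equation is assumed here. \emph{If
$(M,g,H)$ is a steady soliton, the same conclusion holds unless one of
$\so(m)$ with $m\geq3$, $\su(m)$, $\fsp(m)$, $\g_2$,
$\mathfrak{spin}(7)$ occurs as a factor in its standard
representation.} Under these hypotheses we reduce the classification of
generalized K\"ahler, strong HKT and generalized hyper-K\"ahler
structures to Lie theory (Theorem~\ref{classification}). We do not
classify the manifolds on which the excluded factors occur.

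As an application, we show that compact generalized hyper-K\"ahler
manifolds need not be built from hyper-K\"ahler manifolds and groups.
The manifold $SU(3)$ carries a one-parameter family of non-flat,
inhomogeneous generalized hyper-K\"ahler structures
(Theorem~\ref{su3}). The spaces $(SU(p)\times SU(q))/SU(r)$, where
$p,q>r\geq3$ are odd, carry such structures with holonomy $SU(r)$, and
they are not even homotopy equivalent to a product of a Lie group and a
K\"ahler manifold (Theorem~\ref{pqr}). The same method gives large
families of compact generalized K\"ahler--Ricci solitons.

Several ingredients are due to others. The spaces $G\quot K$ are the
targets of the asymmetrically gauged WZW models of physics
\cite{GMM,QS}. We construct them by the reduction of Bursztyn,
Cavalcanti and Gualtieri \cite{BCG}, and the fact that they are
solitons is a case of the work of \v{S}evera and Valach \cite{SV}.
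Homogeneous Ricci flat pairs $(g,H)$ on spaces $(G_1\times G_2)/K$ were
studied in \cite{PR,LW}. The Lie theoretic complex structures that we
use come from \cite{KS,SSTV,ST,Joy}. The proof of the main theorem
adapts Cartan's method of equivalence to the Courant bracket; related
prolongations and frame bundles appear in \cite{CD,PS,HHO}. We rely on
Leistner \cite{Lei} and Galaev \cite{Gal} to decide when the relevant
prolongation vanishes.

The paper is organized as follows.

Section 2 expresses the connections $\nabla^\pm$ and their Ricci
curvature through brackets.

Section 3 constructs the quotients $G\quot K$.

Section 4 proves the main theorem.

Section 5 applies it to generalized K\"ahler structures.

Section 6 constructs the examples.

\section{The Courant bracket}

Let $M$ be a connected $n$ dimensional manifold with a closed
three-form $H$. The bundle $\T M=TM\oplus T^*M$ has a projection $\pi$
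to $TM$, a pairing
$\ip{X+\xi,Y+\eta}=\frac12(\xi(Y)+\eta(X))$, and a {\bf Courant
bracket}, which we write in Dorfman's form:
$$[X+\xi,Y+\eta]=[X,Y]+L_X\eta-\iota_Yd\xi+\iota_Y\iota_XH .$$
The map $\pi$ preserves brackets, and for sections $a,b,c$ and a
function $h$,
\begin{align}
[a,[b,c]]&=[[a,b],c]+[b,[a,c]],\label{C1}\\
\pi(a)\ip{b,c}&=\ip{[a,b],c}+\ip{b,[a,c]},\label{C2}\\
[a,b]+[b,a]&=2\,d\ip{a,b},\label{C3}\\
[a,hb]&=h[a,b]+(\pi(a)h)\,b.\label{C4}
\end{align}
A bundle with a projection, pairing and bracket which is isomorphic to
such a $\T M$ is an {\bf exact Courant algebroid}.

Given a Riemannian metric $g$, put $X_\pm=X\pm g(X)$. These vectors
span orthogonal subbundles $C_\pm$, with $C_+$ positive definite and
$C_-$ negative definite. Conversely, let $C_+$ be a positive definite
subbundle of rank $n$ in an exact Courant algebroid. Then there are a
unique pair $(g,H)$ and a unique isomorphism with $\T M$ which put
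$C_+$ in this form \cite[Chapter 2]{GFS}. The {\bf Bismut connections}
of $(g,H)$ are given by
$$g(\nabla^\pm_XY,Z)=g(\nabla^g_XY,Z)\pm\tfrac12H(X,Y,Z),$$
where $\nabla^g$ is the Levi-Civita connection. Note that
\begin{equation}\label{mixed}
[X,Y]=\nabla^+_XY-\nabla^-_YX .
\end{equation}

\begin{lemma}[\cite{Hit}]\label{bismut}
The $C_+$ component of $[X_-,Y_+]$ is $(\nabla^+_XY)_+$, and the $C_-$
component of $[X_+,Y_-]$ is $(\nabla^-_XY)_-$.
\end{lemma}

\begin{proof}
Expanding with $\nabla^g$ gives
$$g([X,Y],Z)+\bigl(L_X(g(Y))\bigr)(Z)+d(g(X))(Y,Z)=2g(\nabla^g_XY,Z).$$
Hence $\ip{[X_-,Y_+],Z_+}=g(\nabla^+_XY,Z)$ and
$\ip{[X_+,Y_-],Z_-}=-g(\nabla^-_XY,Z)$.
\end{proof}

For a function $f$, let $\dv_fX=\dv X-Xf$ and
$$\Ric_f(Y,X)=\tr\bigl(Z\mapsto R^-(Z,Y)X\bigr)+(\nabla^-_Ydf)(X),$$
where $R^-$ is the curvature of $\nabla^-$. We call $(M,g,H)$ a {\bf
steady soliton} if $\Ric_f=0$ for some $f$. The symmetric and skew
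parts of this condition are the usual equations \cite{GFS}
\begin{equation}\label{soliton}
\Ric^g-\tfrac14H^2+\nabla^gdf=0,\qquad d^*H+\iota_{\nabla f}H=0 .
\end{equation}

\begin{lemma}\label{ricci}
If $\nabla^+Y$ vanishes at a point, then at that point
$$\Ric_f(Y,X)=\dv_f(\nabla^-_YX)-Y(\dv_fX).$$
\end{lemma}

\begin{proof}
By \eqref{mixed}, $[Z,Y]=-\nabla^-_YZ$ at the point. Therefore
$$R^-(Z,Y)X=\nabla^-_Z(\nabla^-_YX)-\bigl(\nabla^-_Y(\nabla^-X)\bigr)(Z).$$
Take the trace in $Z$, using $\tr\nabla^-X=\dv X$, and add
$(\nabla^-_Ydf)(X)=YXf-(\nabla^-_YX)f$.
\end{proof}

We will use this formula on a principal bundle. Let $K$ be a Lie group
whose Lie algebra $\fk$ has an $\Ad$-invariant inner product. Let $K$
act orthogonally on a Euclidean space $V$ with orthonormal basis
$v_1,\ldots,v_n$. For $\phi\in V^*\otimes\fk$, define
$b(\phi)\in\wedge^3V^*$ and $t(\phi)\in V^*$ by
\begin{align*}
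b(\phi)(u,v,w)&=\ip{\phi(u)v,w}+\ip{\phi(v)w,u}+\ip{\phi(w)u,v},\\
t(\phi)(v)&=\textstyle\sum_l\ip{\phi(v_l)v,v_l}.
\end{align*}

Let $p\colon P\to M$ be a principal $K$-bundle with an isometry
$P\times_KV\cong TM$, so that each $q\in P$ is an isometry
$V\to T_{p(q)}M$. Write $x^\sharp$ for the vertical field generated by
$x\in\fk$, or by a $\fk$-valued function $x$. Fix two principal
connections on $P$. The {\bf first connection} is required to induce
$\nabla^+$, and we write $X^h$ for its horizontal lifts. The {\bf
second connection} is arbitrary. For $v\in V$, let $B(v)$ be the vector
field which is horizontal for the second connection and projects to
$qv$ at $q$. For a vector field $X$ on $M$, define an equivariant
function
$$\Xi_X\colon P\to V^*\otimes\fk$$
by requiring that $\Xi_X(v)^\sharp$ be the vertical part of
$[X^h,B(v)]$ with respect to the first connection. Given $f$, we take
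divergences on $P$ with respect to the product of $e^{-f}\mathrm{vol}_g$
and the Haar density of $K$.

\begin{lemma}\label{divergence}
If $\phi\colon P\to V^*\otimes\fk$ is equivariant, then
$\dv(\phi(v)^\sharp)=t(\phi)(v)$. Moreover, at each $q\in P$,
$$X^h\bigl(\dv B(v)\bigr)=t(\Xi_X)(v)-\Ric_f(qv,X).$$
\end{lemma}

\begin{proof}
Write $\phi=\sum\phi^\alpha x_\alpha$ in a basis of $\fk$. By
equivariance, $x^\sharp(\phi(v))=\phi(xv)-[x,\phi(v)]$ for $x\in\fk$.
The fields $x_\alpha^\sharp$ are divergence free and $\fk$ is
unimodular, so
$$\dv(\phi(v)^\sharp)=\sum_\alpha\phi^\alpha(x_\alpha v)
=\sum_{\alpha,l}\phi^\alpha(v_l)\ip{x_\alpha v,v_l}=t(\phi)(v).$$

Choose a local section $\sigma$ of $P$ through $q$ which is horizontal
at $q$ for the first connection, and let $Y=\sigma v$. Then
$\nabla^+Y=0$ at $p(q)$. Since $X^h$ preserves the vertical
distribution, $[X^h,B(v)]$ projects at $q$ to $[X,Y]$, which equals
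$-\nabla^-_{qv}X$ by \eqref{mixed}. Thus
$$[X^h,B(v)]=-W+\Xi_X(v)^\sharp,\qquad\text{where } W_q=(\nabla^-_{qv}X)^h .$$
We have $\dv Z^h=\dv_fZ$ for every vector field $Z$ on $M$. If we
expand $W$ in such lifts, its divergence involves only horizontal
derivatives of the coefficients. Hence $\dv W=\dv_f(\nabla^-_YX)$ at
$q$. Taking the divergence of the bracket gives
$$X^h(\dv B(v))-Y(\dv_fX)=-\dv_f(\nabla^-_YX)+t(\Xi_X)(v)$$
at $q$, and Lemma~\ref{ricci} completes the proof.
\end{proof}

\begin{example}\label{group}
Let $G$ be a connected Lie group with a bi-invariant Riemannian metric.
Write $a^L$ and $a^R$ for the left and right invariant fields
determined by $a\in\g$, and let $H(a^L,b^L,c^L)=-\ip{[a,b],c}$. Then
$\nabla^+a^L=0$, and $\nabla^-a^R=0$ by \eqref{mixed}. Put
$$\lambda(a)=(a^L)_+,\qquad\rho(a)=(-a^R)_- .$$
By Lemma~\ref{bismut} and \eqref{C3}, $[\lambda(a),\rho(b)]=0$. Hence
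$[\lambda(a),\cdot\,]$ and $[\rho(a),\cdot\,]$ preserve $C_+$ and
$C_-$, by \eqref{C2} and \eqref{C4}. Applying $\pi$, we find that
$$[\lambda(a),\lambda(b)]=\lambda([a,b]),\qquad
[\rho(a),\rho(b)]=\rho([a,b]).$$
In particular, $[\lambda(a),\cdot\,]$ and $[\rho(a),\cdot\,]$ are the
Lie derivatives along $a^L$ and $-a^R$.
\end{example}

\section{Quotients of Lie groups}

\begin{definition}\label{gauging}
Let $G$ be as in Example~\ref{group}. A free and proper right action of
a connected Lie group $K$ on $G$ is {\bf balanced} if there are Lie
algebra homomorphisms $i,j\colon\fk\to\g$ so that, for all $x\in\fk$,
$$x^\sharp=(ix)^L-(jx)^R\qquad\text{and}\qquad|ix|=|jx| .$$
In this case we put $\fm_+=(i\fk)^\perp$ and $\fm_-=(j\fk)^\perp$.
\end{definition}

Since the action is free, $i$ and $j$ are injective, and $|ix|$ is an
invariant norm on $\fk$. The group $K$ acts orthogonally on the left
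invariant fields and on the right invariant fields, and hence on
$\fm_+$ and on $\fm_-$. The derivatives of these representations are
$\ad\circ\,i$ and $\ad\circ\,j$.

The sections $\kappa(x)=\lambda(ix)+\rho(jx)$ generate the action of
$K$ on $\T G$, and they span an isotropic subbundle $\mathcal K$ which
projects isomorphically onto the tangent spaces of the orbits. In this
situation, $(\mathcal K^\perp/\mathcal K)/K$ is an exact Courant
algebroid over $G/K$, whose bracket is induced by the bracket of
invariant sections of $\mathcal K^\perp$ \cite[Section 3]{BCG}. The
subbundles $\lambda(\fm_+)$ and $\rho(\fm_-)$ of $\mathcal K^\perp$ are
invariant and orthogonal. They are positive and negative definite,
respectively, and each has rank $\dim G/K$. So they descend to
subbundles $C_+$ and $C_-$, which determine a pair $(g,H)$. We write
$G\quot K$ for the quotient with this structure.

Since $\pi$ identifies $C_\pm$ with the tangent bundle,
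\begin{equation}\label{tangent}
G\times_K\fm_+\;\cong\;T(G/K)\;\cong\;G\times_K\fm_- ,
\end{equation}
and the distributions $\fm_+^L$ and $\fm_-^R$ are principal connections
on $G\to G/K$.

\begin{proposition}\label{quotient}
Consider a balanced action of $K$ on $G$.
\begin{itemize}
\item[a)] Under \eqref{tangent}, $\nabla^+$ is the connection on
$G\times_K\fm_+$ induced by $\fm_-^R$, and $\nabla^-$ is the connection
on $G\times_K\fm_-$ induced by $\fm_+^L$.
\item[b)] If $\fk$ acts faithfully on $\fm_\mp$, then the holonomy
group of $\nabla^\pm$ is the image of $K$ in $O(\fm_\pm)$.
\item[c)] $G\quot K$ is a steady soliton, with
$e^{-f}=\bigl|\det\ip{x_\alpha^\sharp,(ix_\beta)^L}\bigr|$ for an
orthonormal basis $x_\alpha$ of $\fk$. Here the inner product is that
of $G$.
\end{itemize}
\end{proposition}

\begin{proof}
Sections of $C_+$ and $C_-$ are represented by $\lambda(u)$ and
$\rho(w)$, where $u\colon G\to\fm_+$ and $w\colon G\to\fm_-$ are
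equivariant. By Example~\ref{group}, \eqref{C3} and \eqref{C4},
$$[\rho(w),\lambda(u)]=\lambda\bigl(\pi(\rho(w))\,u\bigr)
-\rho\bigl(\pi(\lambda(u))\,w\bigr).$$
Now a) follows from Lemma~\ref{bismut}.

If $jx$ is orthogonal to $[\fm_-,\fm_-]$, then $[jx,\fm_-]=0$. So if
$\fk$ acts faithfully on $\fm_-$, then $\fm_-+[\fm_-,\fm_-]=\g$. The
curvature of $\fm_-^R$ then spans $\fk$, and its holonomy group is $K$.
The same argument applies to $\fm_+^L$. This proves b).

For c), apply Lemma~\ref{divergence} to $P=G$ and $V=\fm_+$, with first
connection $\fm_-^R$ and second connection $\fm_+^L$. Then $B(v)=v^L$.
This field preserves $\fm_-^R$, so $\Xi_X=0$. Evaluating on the frame
$(v_l^L,x_\alpha^\sharp)$, we see that for the stated $f$ the density
on $P$ is the Haar density of $G$. Hence $\dv B(v)=0$, and so
$\Ric_f=0$.
\end{proof}

\section{Holonomy}

We now prove the converse of Proposition~\ref{quotient}. We begin with
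linear algebra.

\begin{definition}
Let $\fk\subset\so(V)$ be a subalgebra. A {\bf Riemannian factor} of
$\fk$ is a nonzero ideal $\fa$ whose action on the subspace $\fa V$ is
the holonomy representation of an irreducible Riemannian manifold. It
is a {\bf Berger factor} if this action is one of the following:
\begin{gather*}
\so(m)\text{ on }\R^m\ (m\geq3),\qquad
\su(m)\text{ on }\C^m\ (m\geq2),\qquad
\fsp(m)\text{ on }\mathbb H^m,\\
\g_2\text{ on }\R^7,\qquad\mathfrak{spin}(7)\text{ on }\R^8 .
\end{gather*}
\end{definition}

Note that $\fa$ acts trivially on $(\fa V)^\perp$. For example,
$\su(m)$ acting diagonally on two or more copies of $\C^m$ has no
Riemannian factor.

Let $\mathcal P(\fk)\subset V^*\otimes\fk$ be the kernel of $b$, and
let $\mathcal P_0(\fk)$ be the common kernel of $b$ and $t$. We use two
results from Lorentzian holonomy theory. Leistner \cite{Lei} proved
that if $\fk\subset\so(V)$ is spanned by the values of the elements of
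$\mathcal P(\fk)$, then $\fk$ is the holonomy algebra of a Riemannian
manifold. Galaev \cite{Gal} proved that an irreducible Riemannian
holonomy algebra has $\mathcal P_0\neq0$ only if it is one of $\so(m)$
with $m\geq3$, $\mathfrak u(m)$ or $\su(m)$ with $m\geq2$,
$\fsp(m)\oplus\fsp(1)$, $\fsp(m)$, $\g_2$ or $\mathfrak{spin}(7)$, in
its standard representation.

\begin{lemma}\label{algebra}
If $\fk$ has no Riemannian factor, then $\mathcal P(\fk)=0$. If $\fk$
has no Berger factor, then $\mathcal P_0(\fk)=0$.
\end{lemma}

\begin{proof}
The values of the elements of $\mathcal P(\fk)$ span an ideal $\fa$,
and $\mathcal P(\fa)=\mathcal P(\fk)$. By Leistner's theorem and the de
Rham decomposition, $\fa=\bigoplus\fa_s$, where the $\fa_s$ are
irreducible Riemannian holonomy algebras acting on mutually orthogonal
subspaces $V_s=\fa_sV$. Since $\fk$ is reductive, an ideal of an ideal
of $\fk$ is an ideal. This proves the first claim.

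Let $\phi\in\mathcal P(\fk)$. If $v,w\in V_s$ and $u\perp V_s$, then
$\ip{\phi(u)v,w}=b(\phi)(u,v,w)=0$. Therefore $\phi=\sum\phi_s$, with
$\phi_s\in\mathcal P(\fa_s)\subset V_s^*\otimes\fa_s$ and
$t(\phi_s)\in V_s^*$. If $\mathcal P_0(\fk)\neq0$, it follows that some
$\fa_s$ is on Galaev's list. Each algebra on that list has a Berger
factor.
\end{proof}

For the rest of this section, fix $(M,g,H)$ and let $V=\R^n$. Let
$p\colon P\to M$ be the holonomy bundle of $\nabla^+$ through an
orthonormal frame. Its structure group $K\subset O(V)$ is the holonomy
group, which need not be connected or closed. Let $k=\dim K$. We use
the notation of Section 2, and ``horizontal'' refers to the first
connection. Any two points of $P$ are joined by a horizontal path, so a
function which is killed by every $X^h$ is constant.

Give $\T P$ the bracket twisted by $p^*H$. Let $\theta$ be the
tautological $V$-valued one-form on $P$. Define sections of $\T P$ by
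$$\widehat X=X^h-p^*g(X),\qquad e(v)=B(v)+\ip{\theta,v},$$
for vector fields $X$ on $M$ and $v\in V$. The $\widehat X$ span a
negative definite subbundle $N$ of rank $n$, and
$\ip{e(v),e(w)}=\ip{v,w}$. The vertical bundle $\mathcal K\subset TP$
is isotropic, and $N$, $e(V)$ and $\mathcal K$ are mutually orthogonal.
By a dimension count,
\begin{equation}\label{perp}
(e(V)\oplus\mathcal K)^\perp=N\oplus\mathcal K .
\end{equation}
For $x\in\fk$, the bracket with $x^\sharp$ is the Lie derivative, so
$[x^\sharp,\widehat X]=0$ and $[x^\sharp,e(v)]=e(xv)$.

\begin{lemma}\label{brackets}
Let $s$ be a section of $N\oplus\mathcal K$ with vertical component
$x^\sharp$, where $x\colon P\to\fk$. Then for all $v,w\in V$,
$$\ip{[s,e(v)],e(w)}=-\ip{[e(v),s],e(w)}=\ip{[e(v),e(w)],s}=\ip{xv,w}.$$
Moreover, $[\widehat X,e(v)]-\Xi_X(v)^\sharp$ is a section of $N$.
\end{lemma}

\begin{proof}
Since $s\perp e(V)$, the first three expressions agree by \eqref{C2}
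and \eqref{C3}. The third is tensorial in $s$. So it is enough to
consider $s=x^\sharp$ with $x$ constant, for which the claim is clear,
and $s=\widehat X$.

Let $Y$ and $Z$ be vector fields on $M$, represented by equivariant
functions $y,z\colon P\to V$. The sections $\widehat X$, $e(y)$ and
$e(z)$ project to $X_-$, $Y_+$ and $Z_+$. By Lemma~\ref{bismut},
$$\ip{[\widehat X,e(y)],e(z)}=g(\nabla^+_XY,Z)=\ip{X^hy,z}.$$
Expanding the left side with \eqref{C4}, we get
$\ip{[\widehat X,e(v)],e(w)}=0$, as required.

By \eqref{C2}, $[\widehat X,e(v)]$ is also orthogonal to $\mathcal K$.
So it lies in $N\oplus\mathcal K$ by \eqref{perp}. Its projection to
$TP$ is $[X^h,B(v)]$, which gives the last claim.
\end{proof}

The next lemma is the only place where the hypothesis on the holonomy
is used.

\begin{lemma}\label{normalize}
Assume either that $\mathcal P(\fk)=0$, or that $(M,g,H)$ is a steady
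soliton and $\mathcal P_0(\fk)=0$. Then the second connection can be
chosen so that $\Xi_X=0$ for all $X$.
\end{lemma}

\begin{proof}
Define an equivariant function $\tau\colon P\to\wedge^3V^*$ by
$$\tau(u,v,w)=\ip{[e(u),e(v)],e(w)} .$$
It is skew by \eqref{C2} and \eqref{C3}. By \eqref{C1} and \eqref{C2},
$X^h\tau(u,v,w)$ is the sum of the three terms obtained by applying
$[\widehat X,\cdot\,]$ to one of $e(u)$, $e(v)$, $e(w)$. Hence
Lemma~\ref{brackets} gives
$$X^h\tau=b(\Xi_X).$$
Changing the second connection replaces $e(v)$ by
$e(v)+\phi(v)^\sharp$, where $\phi\colon P\to V^*\otimes\fk$ is an
arbitrary equivariant function. By Lemma~\ref{brackets}, this replaces
$\tau$ by $\tau+b(\phi)$. Indeed, the terms of higher order in $\phi$
vanish, because the bracket of two vertical fields is vertical.

In the first case, put $c=\tau$ and $\partial=b$. In the second case,
put $c=(\tau,\dv B)$ and $\partial=(b,t)$, both with values in
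$\wedge^3V^*\oplus V^*$. By Lemma~\ref{divergence}, in either case
$X^hc=\partial\Xi_X$, and a change of the second connection replaces
$c$ by $c+\partial\phi$.

Write $c=c_0+c_1$, where $c_1$ lies in the image of $\partial$ and
$c_0$ is orthogonal to it. Then $X^hc_0=0$ for all $X$. Since
$\partial$ is a map of orthogonal representations of $K$, there is an
equivariant $\phi$ with $\partial\phi=-c_1$. For the new connection we
have $c=c_0$, and hence $\partial\Xi_X=0$. By assumption, $\partial$ is
injective.
\end{proof}

From now on we assume that $\Xi_X=0$ for all $X$. Define
$$\fd=\bigl\{s\in C^\infty(N^\perp)\;\big|\;
[s,C^\infty(N)]\subset C^\infty(N)\bigr\}.$$

\begin{lemma}\label{liealgebra}
The space $\fd$ is a Lie algebra. The pairing of any two of its
elements is constant, and defines an invariant form of signature
$(n+k,k)$. Evaluation at any point is an isomorphism from $\fd$ onto
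the fiber of $N^\perp$. The map $s\mapsto\pi(s)$ from $\fd$ to vector
fields on $P$ is injective.
\end{lemma}

\begin{proof}
If $s\in\fd$, then $[s,\cdot\,]$ preserves $N^\perp$ by \eqref{C2}.
Hence $\fd$ is closed under the bracket by \eqref{C1}. If $s,s'\in\fd$,
then $[\widehat X,s]=-[s,\widehat X]$ lies in $N$, and likewise for
$s'$. So $X^h\ip{s,s'}=0$ by \eqref{C2}, and $\ip{s,s'}$ is constant.
By \eqref{C3} and \eqref{C2}, the bracket on $\fd$ is skew and the form
is invariant.

Clearly $x^\sharp\in\fd$ for $x\in\fk$. Since $\Xi_X=0$,
Lemma~\ref{brackets} shows that $e(v)\in\fd$. Thus $\fd$ contains the
sections
\begin{equation}\label{generators}
x^\sharp,\qquad e(v),\qquad[e(v),e(w)]\qquad(x\in\fk,\ v,w\in V).
\end{equation}
These span every fiber of $N^\perp$. Indeed, by \eqref{perp} a vector
in $N^\perp$ which is orthogonal to the first two families is some
$y^\sharp$. If it is also orthogonal to the third, then $\ip{yv,w}=0$
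for all $v$ and $w$, so $y=0$. Since pairings are constant, an element
of $\fd$ which vanishes at one point is orthogonal to
\eqref{generators} everywhere, and so is zero. Hence evaluation is an
isomorphism, and the signature is that of $N^\perp$.

Finally, suppose that $\pi(s)=0$. Then $s$ is a one-form which vanishes
on horizontal vectors and is constant on each $x^\sharp$. So
$s=\xi\circ A$, where $A$ is the first connection form and
$\xi\in\fk^*$. The one-form $[s,\widehat X]=-\iota_{X^h}ds$ lies in
$N$, and therefore vanishes. Thus $\xi$ kills all values of the
curvature on $P$. These span $\fk$ by the Ambrose--Singer theorem, so
$s=0$.
\end{proof}

Up to this point compactness has played no role, and we have no control
on the type of $\fd$.

\begin{lemma}\label{compact}
If $M$ is compact, then the vector fields in $\pi(\fd)$ are complete,
and $\fd$ is the orthogonal sum of a positive definite ideal $\g$ and a
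negative definite ideal $\fd_-$.
\end{lemma}

\begin{proof}
The group $K$ acts on $\fd$. By \eqref{generators}, this representation
is a quotient of $\fk\oplus V\oplus\wedge^2V$, so it preserves a norm.
Give $P$ a $K$-invariant Riemannian metric which agrees with $g$ on
horizontal vectors. Since $P/K$ is compact, this metric is complete and
each field in $\pi(\fd)$ has bounded length. Hence these fields are
complete. We identify $\fd$ with $\pi(\fd)$, and let $D$ be the group
of diffeomorphisms generated by their flows.

The horizontal distribution is $\pi(N)$, and its metric is the negative
of the pairing on $N$. By the definition of $\fd$ and \eqref{C2}, $D$
preserves both. Moreover $D$ is transitive, since the fields $B(v)$ and
$x^\sharp$ span $TP$. Therefore the iterated brackets of horizontal
fields span a distribution of constant rank. Its leaves contain the
horizontal paths, so it is all of $TP$. Let $d(q,q')$ be the infimum of
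the lengths of horizontal paths from $q$ to $q'$. By the
Chow--Rashevskii theorem, $d$ is a metric which induces the topology of
$P$. It dominates the Riemannian distance, so its bounded sets are
relatively compact. Both $D$ and $K$ act by isometries of $d$.

We claim that $D$ acts on $\fd$ by a bounded group of linear maps.
Suppose not, and fix $q_0\in P$. Composing elements of $D$ with
elements of $K$, we find isometries $\gamma_m$ which preserve $\fd$, so
that the points $\gamma_m(q_0)$ stay in a compact set and the norms of
$(\gamma_m)_*$ on $\fd$ tend to infinity. After passing to a
subsequence, there are $s_m\to0$ in $\fd$ so that
$s_m'=(\gamma_m)_*s_m$ converges to some $s'\neq0$. Given $q\in P$, the
points $q_m=\gamma_m^{-1}(q)$ stay in a compact set, because
$d(q_m,q_0)=d(q,\gamma_m(q_0))$. Hence, for every $r\in\R$,
$$d\bigl(\exp(rs'_m)q,\,q\bigr)=d\bigl(\exp(rs_m)q_m,\,q_m\bigr)
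\longrightarrow0 .$$
So the flow of $s'$ is trivial, which contradicts
Lemma~\ref{liealgebra}.

It follows that $\fd$ has an invariant positive definite inner product.
With respect to it, the form of Lemma~\ref{liealgebra} is given by an
invertible symmetric operator which commutes with $\ad\fd$. Let $\g$
and $\fd_-$ be the sums of its positive and negative eigenspaces.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $(M,g)$ be a compact connected Riemannian manifold with a closed
three-form $H$, and let $\fk$ be the holonomy algebra of $\nabla^+$.
Assume that one of the following holds.
\begin{itemize}
\item[a)] $\fk$ has no Riemannian factor.
\item[b)] $(M,g,H)$ is a steady soliton and $\fk$ has no Berger factor.
\end{itemize}
Then the universal cover of $(M,g,H)$ is isomorphic to
$G\quot\widetilde K$, for a balanced action of a connected Lie group
$\widetilde K$ with Lie algebra $\fk$ on a simply connected Lie group
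$G$ with a bi-invariant metric. The holonomy groups of $\nabla^\pm$ on
$G\quot\widetilde K$ are the images of $\widetilde K$ in $O(\fm_\pm)$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{algebra} and~\ref{normalize}, we may assume that
$\Xi_X=0$, so that Lemmas~\ref{liealgebra} and~\ref{compact} apply.
Pull everything back to the universal cover $\widetilde P$ of $P$. This
is a principal bundle over the universal cover $\widetilde M$ of $M$.
Its structure group $\widetilde K$ is a connected covering group of the
identity component of $K$.

The ideal $\g$ has dimension $n+k=\dim\widetilde P$. So it spans a
maximal positive definite subbundle of $\T\widetilde P$, whose
orthogonal complement is spanned by $N$ and $\fd_-$. This subbundle
determines a metric and a closed three-form on $\widetilde P$. The
fields in $\pi(\g)$ are complete, form a Lie algebra, and trivialize
the tangent bundle. Hence we may identify $\widetilde P$ with the
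simply connected Lie group $G$ with Lie algebra $\g$, so that they
become the left invariant fields. Their inner products are given by the
invariant form on $\g$, so the metric is bi-invariant. Since
$[\g,\cdot\,]$ preserves $N$ and kills $\fd_-$, these fields are
parallel for the connection $\nabla^+$ of $\widetilde P$, by
Lemma~\ref{bismut}. This determines the torsion. We have thus
identified $\T\widetilde P$ with the Courant algebroid of
Example~\ref{group}, so that $a\in\g$ becomes $\lambda(a)$.

The elements of $\fd_-$ commute with $\lambda(\g)$. By
Lemma~\ref{bismut} they are $\nabla^-$-parallel, so they lie in
$\rho(\g)$. Decomposing $x^\sharp\in\g\oplus\fd_-$, we therefore get
$$x^\sharp=\lambda(ix)+\rho(jx)\qquad(x\in\fk)$$
for Lie algebra homomorphisms $i$ and $j$. Since $x^\sharp$ is
isotropic, $|ix|=|jx|$. So the action of $\widetilde K$ is balanced,
and $\mathcal K$ is the subbundle used in Section 3. Since $j$ is
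injective and $\dim\fd_-=k$, we have $\fd_-=\rho(j\fk)$. Therefore
$N=\rho(\fm_-)$.

In the original description of $\T\widetilde P$, we have
$\mathcal K^\perp=T\widetilde P\oplus p^*T^*\widetilde M$. So
$(\mathcal K^\perp/\mathcal K)/\widetilde K$ is $\T\widetilde M$ with
the bracket twisted by $H$, and $N$ descends to $C_-$. Hence
$\widetilde M=G\quot\widetilde K$.

Finally, $\fm_-^R=\pi(N)$ is bracket generating, which gives the
holonomy of $\nabla^+$. The $\fk$-modules $\fm_+$ and $V$ are both
complements to $\fk$ in $\fk^\perp\subset\fd$. So $\fk$ acts faithfully
on $\fm_+$, and Proposition~\ref{quotient} gives the holonomy of
$\nabla^-$.
\end{proof}

\begin{remark}
For $\fk=0$ we recover the compact case of the theorem of Cartan and
Schouten for closed torsion. In case a), Proposition~\ref{quotient}
shows that the soliton equations on the universal cover are a
\emph{consequence} of the holonomy assumption. Case b) applies, for
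example, to every compact steady soliton whose holonomy algebra is
abelian. Neither hypothesis on $\fk$ can be dropped, as Calabi--Yau
manifolds with $H=0$ show.
\end{remark}

\section{Generalized K\"ahler structures}

We use the bi-Hermitian description of \cite{GHR,Gua}. A {\bf
generalized K\"ahler structure} on $(M,g,H)$ is a pair of orthogonal
complex structures $J_\pm$ with $\nabla^\pm J_\pm=0$. A {\bf strong HKT
structure} is a triple $I_1,I_2,I_3=I_1I_2$ of orthogonal complex
structures which are $\nabla^+$-parallel. A {\bf generalized
hyper-K\"ahler structure} consists of such a triple for $\nabla^+$ and
another for $\nabla^-$. All these complex structures are required to be
integrable.

\begin{definition}
Given a balanced action of $K$ on $G$, a $K$-invariant orthogonal
complex structure on $\fm_+$ or $\fm_-$ is {\bf algebraic} if its
$\newi$ eigenspace is a subalgebra of $\g_\C$. An {\bf algebraic
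triple} consists of three algebraic complex structures with
$I_1I_2=I_3$.
\end{definition}

\begin{lemma}\label{integrable}
A $K$-invariant orthogonal complex structure on $\fm_\pm$ induces a
$\nabla^\pm$-parallel orthogonal almost complex structure on
$G\quot K$. The latter is integrable exactly if the former is
algebraic.
\end{lemma}

\begin{proof}
The first claim follows from Proposition~\ref{quotient}. We prove the
second for $\fm_+$; the proof for $\fm_-$ is the same. Let $\ell$ be
the $\newi$ eigenspace. It is isotropic and $K$-invariant, so
$\ip{[a,a'],ix}=\ip{[ix,a],a'}=0$ for $a,a'\in\ell$ and $x\in\fk$. Thus
$[\ell,\ell]\subset(\fm_+)_\C$. Vector fields of type $(1,0)$
correspond to equivariant functions $u\colon G\to\ell$. For two such
functions, \eqref{C3} and \eqref{C4} give
$$[\lambda(u),\lambda(u')]=
\lambda\bigl([u,u']+\pi(\lambda(u))\,u'-\pi(\lambda(u'))\,u\bigr)
+2\ip{du,u'},$$
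and the last term vanishes because $\ell$ is isotropic. So the bracket
of the two vector fields has type $(1,0)$ exactly if $[u,u']$ takes
values in $\ell$.
\end{proof}

\begin{theorem}\label{classification}
A pair of algebraic complex structures on $\fm_+$ and $\fm_-$ makes
$G\quot K$ a generalized K\"ahler steady soliton. An algebraic triple
on $\fm_+$ makes it a strong HKT manifold, and algebraic triples on
both $\fm_+$ and $\fm_-$ make it generalized hyper-K\"ahler.

Conversely, let $M$ be compact and connected, and let $\fk$ be the
holonomy algebra of $\nabla^+$. In each of the following cases, the
universal cover of $M$, with all its complex structures, arises in this
way.
\begin{itemize}
\item[a)] $M$ is generalized K\"ahler, and $\fk$ has no Riemannian
factor.
\item[b)] $M$ is a generalized K\"ahler steady soliton, and $\fk$ has
no Berger factor $\su(m)$ or $\fsp(m)$.
\item[c)] $M$ is strong HKT or generalized hyper-K\"ahler, and $\fk$
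has no Berger factor $\fsp(m)$, $m\geq1$.
\end{itemize}
\end{theorem}

\begin{proof}
The first paragraph follows from Lemma~\ref{integrable} and
Proposition~\ref{quotient}.

Let $\fa$ be a Riemannian factor of $\fk$. Every $\nabla^+$-parallel
complex structure commutes with $\fa$, and so preserves $\fa V$. In
case b), this rules out the Berger factors $\so(m)$, $\g_2$ and
$\mathfrak{spin}(7)$, whose representations are of real type. In case
c), $\fa$ would be the holonomy algebra of an irreducible
hyper-K\"ahler manifold, which is $\fsp(m)$ by Berger's theorem. So
Theorem~\ref{main} applies in all three cases. By its last assertion,
each $\nabla^\pm$-parallel complex structure comes from an invariant
complex structure on $\fm_\pm$. This is algebraic by
Lemma~\ref{integrable}.
\end{proof}

\section{Constructing generalized hyper-K\"ahler structures}

\subsection{Review}

We need a supply of algebraic complex structures. The two constructions
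in this subsection are known; see \cite{KS} for the first and
\cite{SSTV,ST,Joy} for the second. We include the short verifications.

First, suppose that $\dim G/K$ is even, and that
\begin{equation}\label{levi}
[\fl,\fl]\subset i\fk\subset\fl,
\end{equation}
where $\fl$ is the centralizer of some $z\in\g$. Let $\mathfrak n$ be
the sum of the eigenspaces of $-\newi\ad z$ with positive eigenvalue.
The space $\mathfrak z=\fl\cap\fm_+$ is central in $\fl$ and has even
dimension. If $\mathfrak z'\subset\mathfrak z_\C$ is maximal isotropic,
then $\mathfrak z'\oplus\mathfrak n$ is a $K$-invariant subalgebra
which is maximal isotropic in $(\fm_+)_\C$. So it defines an algebraic
complex structure on $\fm_+$. The same applies to $j$ and $\fm_-$.

Second, for $m\geq3$ the splitting $\C^m=\C^2\oplus\C^{m-2}$ gives an
orthogonal decomposition
\begin{equation}\label{step}
\su(m)=\R y\oplus\su(2)\oplus\ff\oplus\su(m-2).
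\end{equation}
Here $y$ commutes with $\su(2)\oplus\su(m-2)$, and
$\ff\cong\operatorname{Hom}(\C^{m-2},\C^2)$ consists of the
off-diagonal blocks. Choose $e_1,e_2,e_3\in\su(2)$ with $e_\nu^2=-1$
and $e_1e_2=e_3$ as $2\times2$ matrices.

\begin{lemma}\label{joyce}
Let $\su(m)$ be a subalgebra of $\g$, and let $e_0\in\g$ commute with
$\su(2)$ and satisfy $|e_0|=|e_1|$. Then
$\R e_0\oplus\su(2)\oplus\ff$ has orthogonal complex structures
$I_1,I_2,I_3=I_1I_2$ whose $\newi$ eigenspaces are subalgebras. They
commute with $\ad x$ for every $x\in\g$ which preserves $\ff$ and
commutes with $e_0,\ldots,e_3$.
\end{lemma}

\begin{proof}
The three summands are orthogonal, since they are distinct isotypic
representations of $\su(2)$. Identify $\R e_0\oplus\su(2)$ with the
quaternions so that $e_0=1$. Let $I_\nu$ be left multiplication by
$e_\nu$ on this space, and let $I_\nu=\ad e_\nu$ on $\ff$. Only the
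claim about subalgebras needs proof, and by symmetry we may take
$\nu=1$. The nonzero eigenvalues of $-\newi\ad e_1$ on $\su(m)_\C$ are
$\pm1$ and $\pm2$. The $\newi$ eigenspace of $I_1$ is the sum of the
line spanned by $e_0-\newi e_1$, the eigenspace $E_1\subset\ff_\C$, and
the eigenspace $E_2=\C(e_2-\newi e_3)$. Clearly $E_1\oplus E_2$ is a
subalgebra. It is normalized by $e_1$, and also by $e_0$ provided that
$[e_0,\su(m)]\subset\su(m)$. We include this last condition among the
hypotheses on $e_0$; it holds in both applications below.
\end{proof}

Let $r\geq1$, and let $m-r$ be positive and even. Apply the lemma to
\eqref{step} with $e_0\in\R y$, then to $\su(m-2)$, and so on, stopping
at $\su(r)$. The subalgebras found at later steps normalize those found
at earlier steps, so their sum is a subalgebra. We conclude that
\emph{the orthogonal complement of $\su(r)$ in $\su(m)$ has an
$SU(r)$-invariant triple $I_1,I_2,I_3=I_1I_2$ of orthogonal complex
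structures whose $\newi$ eigenspaces are subalgebras}. Taking $r=1$, we
get such a triple on $\su(m)$ for every odd $m$.

\subsection{Examples}

\begin{example}\label{homogeneous}
Let $G_1$ and $G_2$ be compact connected Lie groups which contain a
compact connected group $K$. Choose bi-invariant metrics on them which
induce the same metric on $K$. Then
$$(g_1,g_2)\cdot k=(g_1k,\,k^{-1}g_2)$$
is a balanced action on $G=G_1\times G_2$, with $ix=(x,0)$ and
$jx=(0,x)$. If $\fm_s$ is the orthogonal complement of $\fk$ in $\g_s$,
then
$$\fm_+=\fm_1\oplus\g_2,\qquad\fm_-=\g_1\oplus\fm_2 .$$
The group $K$ acts \emph{trivially} on the summands $\g_2\subset\fm_+$
and $\g_1\subset\fm_-$. Since $(jx)^R$ is orthogonal to $(i\fk)^L$, the
function $f$ in Proposition~\ref{quotient} is constant. So both Bismut
connections are Ricci flat.

Suppose that $\fk$ satisfies \eqref{levi} in both $\g_1$ and $\g_2$.
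Then $G\quot K$ is a compact generalized K\"ahler steady soliton, after
we multiply $G_1$ by a circle if the dimension is odd. Every compact
simple Lie algebra other than those of types $G_2$, $F_4$ and $E_8$ has
the form $[\fl,\fl]$ in a larger simple Lie algebra $\g_1$. Taking two
copies of this algebra, we see that each of them is the holonomy
algebra of both Bismut connections on some compact generalized K\"ahler
soliton. In these examples the Bismut Ricci forms vanish as well,
because the holonomy is semisimple.
\end{example}

\begin{theorem}\label{pqr}
Let $p,q>r\geq3$ be odd. Then
$$M=(SU(p)\times SU(q))/SU(r)$$
has a generalized hyper-K\"ahler structure for which $\nabla^+$ and
$\nabla^-$ are Ricci flat and have holonomy group $SU(r)$. The manifold
$M$ is compact and $2$-connected. It is not homotopy equivalent to the
product of a compact Lie group and a compact K\"ahler manifold.
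\end{theorem}

\begin{proof}
Use Example~\ref{homogeneous}, with the metric $-\tr(xy)$ on both
factors. By the preceding subsection, each of $\fm_1$, $\fm_2$,
$\su(p)$ and $\su(q)$ carries a triple whose eigenspaces are
subalgebras, and the triples on $\fm_1$ and $\fm_2$ are
$SU(r)$-invariant. Since $K$ acts trivially on the remaining summands,
we get algebraic triples on $\fm_+$ and $\fm_-$. So $M$ is generalized
hyper-K\"ahler by Theorem~\ref{classification}. The group $SU(r)$ acts
faithfully on $\fm_\pm$, so Proposition~\ref{quotient} gives the
holonomy.

The exact homotopy sequence shows that $M$ is $2$-connected. The
inclusion of $SU(r)$ in $SU(p)$ is injective on rational homotopy
groups. Hence $\pi_3(M)$ and $\pi_5(M)$ have rank one, while
$\pi_{2r+1}(M)$ has rank two. Suppose that $M$ is homotopy equivalent
to a product as in the statement. Since $b_2(M)=0$, the K\"ahler factor
is a point. The group is simply connected, and it is simple because
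$\pi_3$ has rank one. Since $\pi_5$ is infinite, it is a special
unitary group. But the homotopy groups of such a group have rank at
most one.
\end{proof}

The smallest of these manifolds has dimension $40$. There are also
examples in dimension eight. Their metrics are current--current
deformations, in the sense of \cite{HS}, of the bi-invariant metric.

\begin{theorem}\label{su3}
The manifold $SU(3)$ carries a family of generalized hyper-K\"ahler
structures $(g_a,H_a)$, $a>0$, for which $\nabla^+$ and $\nabla^-$ have
holonomy group $U(1)$. No two of the pairs $(g_a,H_a)$ are isomorphic,
even after rescaling. None of them is homogeneous, and none is the
product of a hyper-K\"ahler manifold and a Lie group with its flat
connections.
\end{theorem}

\begin{proof}
Let $G=SU(3)\times\R$. Normalize the metric so that
$y=\newi\operatorname{diag}(1,1,-2)$ and the generator of $\R$ have
unit length. Let $K=\R$ act by
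$$(h,\tau)\cdot s=\bigl(e^{-sy}\,h\,e^{sy},\ \tau+2as\bigr).$$
This action is free and proper, and the quotient is diffeomorphic to
$SU(3)$. It is balanced, with $i(1)=(y,a)$ and $j(1)=(y,-a)$. By
\eqref{step},
$$\fm_\pm=\R e_0^\pm\oplus\su(2)\oplus\ff,$$
where $e_0^\pm$ is a multiple of $(ay,\mp1)$, which we scale so that
$|e_0^\pm|=|e_1|$. This vector commutes with $\su(2)$ and with $y$, and
it normalizes $\su(3)$. So Lemma~\ref{joyce} gives algebraic triples on
$\fm_\pm$, and $G\quot K$ is generalized hyper-K\"ahler. Since $K$ acts
on $\ff\cong\C^2$ by a nontrivial character, both holonomy groups are
$U(1)$ by Proposition~\ref{quotient}. As $b_2(SU(3))=0$, a product
decomposition as in the statement could have no hyper-K\"ahler factor,
and would force the connections to be flat.

By Proposition~\ref{quotient}, $e^{-f}$ is a constant multiple of
$$1-\ip{\Ad_hy,y}+2a^2=\tfrac32\bigl(1-|h_{33}|^2\bigr)+2a^2 .$$
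On a compact manifold, \eqref{soliton} determines $f$ from $(g,H)$ up
to a constant, and rescaling $(g,H)$ does not change $f$. Here
$$\max f-\min f=\log\Bigl(1+\frac{3}{4a^2}\Bigr).$$
This number is nonzero, so $(g_a,H_a)$ is not homogeneous. It also
determines $a$.
\end{proof}

\begin{remark}
The examples in Theorems~\ref{pqr} and~\ref{su3} have no Riemannian
factor in their holonomy, so they belong to the class described by
Theorem~\ref{main}. Berger factors can also occur on quotients: take
$G_1=G_2=SU(r+1)$ and $K=SU(r)$ in Example~\ref{homogeneous}. We do not
know whether every compact generalized hyper-K\"ahler manifold is
locally the product of a hyper-K\"ahler manifold and a quotient
$G\quot K$. By Theorem~\ref{classification}, the only remaining case is
that of a factor $\fsp(m)$ acting on $\mathbb H^m$.
\end{remark}

\begin{thebibliography}{BFGV}

\bibitem[AFSU]{AFSU} V. Apostolov, X. Fu, J. Streets and Y.
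Ustinovskiy, \emph{The generalized K\"ahler Calabi--Yau problem},
arXiv:2211.09104.

\bibitem[ALL]{ALL} V. Apostolov, A. Lahdili and K.-H. Lee,
\emph{Pluriclosed 3-folds with vanishing Bismut Ricci form: general
theory in the quasi-regular case}, arXiv:2601.04937.

\bibitem[ASU]{ASU} V. Apostolov, J. Streets and Y. Ustinovskiy,
\emph{Variational structure and uniqueness of generalized
K\"ahler--Ricci solitons}, Peking Math. J. \textbf{6} (2023).

\bibitem[Bri]{Bri} B. Brienza, \emph{Generalized K\"ahler BHE
threefolds}, arXiv:2610.30130.

\bibitem[BFGV]{BFGV} B. Brienza, A. Fino, G. Grantcharov and M.
Verbitsky, \emph{On the structure of compact strong HKT manifolds},
preprint, 2025.

\bibitem[BCG]{BCG} H. Bursztyn, G. Cavalcanti and M. Gualtieri,
\emph{Reduction of Courant algebroids and generalized complex
structures}, Adv. Math. \textbf{211} (2007), 726--765.

\bibitem[CS]{CS} \'E. Cartan and J. A. Schouten, \emph{On Riemannian
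geometries admitting an absolute parallelism}, Proc. Akad. Wetensch.
Amsterdam \textbf{29} (1926), 933--946.

\bibitem[ClS]{ClS} R. Cleyton and A. Swann, \emph{Einstein metrics via
intrinsic or parallel torsion}, Math. Z. \textbf{247} (2004), 513--528.

\bibitem[CD]{CD} V. Cort\'es and L. David, \emph{Generalized
connections, spinors, and integrability of generalized structures on
Courant algebroids}, Mosc. Math. J. \textbf{21} (2021).

\bibitem[Gal]{Gal} A. S. Galaev, \emph{One component of the curvature
tensor of a Lorentzian manifold}, J. Geom. Phys. \textbf{60} (2010),
962--971.

\bibitem[GFS]{GFS} M. Garcia-Fernandez and J. Streets,
\emph{Generalized Ricci flow}, University Lecture Series \textbf{76},
Amer. Math. Soc., 2021.

\bibitem[GHR]{GHR} S. J. Gates, C. M. Hull and M. Ro\v{c}ek,
\emph{Twisted multiplets and new supersymmetric nonlinear
$\sigma$-models}, Nuclear Phys. B \textbf{248} (1984), 157--186.

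\bibitem[GMM]{GMM} E. Guadagnini, M. Martellini and M. Mintchev,
\emph{Scale-invariant sigma models on homogeneous spaces}, Phys. Lett.
B \textbf{194} (1987).

\bibitem[Gua]{Gua} M. Gualtieri, \emph{Generalized K\"ahler geometry},
Comm. Math. Phys. \textbf{331} (2014), 297--331.

\bibitem[HS]{HS} S. F. Hassan and A. Sen, \emph{Marginal deformations
of WZNW and coset models from $O(d,d)$ transformations}, Nuclear Phys.
B \textbf{405} (1993), 143--165.

\bibitem[HHO]{HHO} F. Hassler, O. Hul\'ik and D. Osten, \emph{Current
algebra and generalized Cartan geometry}, Phys. Rev. D \textbf{110}
(2024).

\bibitem[Hit]{Hit} N. Hitchin, \emph{Brackets, forms and invariant
functionals}, Asian J. Math. \textbf{10} (2006), 541--560.

\bibitem[Joy]{Joy} D. Joyce, \emph{Compact hypercomplex and
quaternionic manifolds}, J. Differential Geom. \textbf{35} (1992),
743--761.

\bibitem[KS]{KS} Y. Kazama and H. Suzuki, \emph{New $N=2$
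superconformal field theories and superstring compactification},
Nuclear Phys. B \textbf{321} (1989), 232--268.

\bibitem[LW]{LW} J. Lauret and C. Will, \emph{Bismut Ricci flat
generalized metrics on compact homogeneous spaces}, Trans. Amer. Math.
Soc. \textbf{376} (2023).

\bibitem[Lei]{Lei} T. Leistner, \emph{On the classification of
Lorentzian holonomy groups}, J. Differential Geom. \textbf{76} (2007),
423--484.

\bibitem[LT]{LT} Y. Lin and S. Tolman, \emph{Symmetries in generalized
K\"ahler geometry}, Comm. Math. Phys. \textbf{268} (2006), 199--222.

\bibitem[PR]{PR} F. Podest\`a and A. Raffero, \emph{Infinite families
of homogeneous Bismut Ricci flat manifolds}, Commun. Contemp. Math.
\textbf{26} (2024).

\bibitem[PS]{PS} M. Pol\'a\v{c}ek and W. Siegel, \emph{Natural
curvature for manifest T-duality}, J. High Energy Phys. 01 (2014), 026.

\bibitem[QS]{QS} T. Quella and V. Schomerus, \emph{Asymmetric cosets},
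J. High Energy Phys. 02 (2003), 030.

\bibitem[SV]{SV} P. \v{S}evera and F. Valach, \emph{Courant algebroids,
Poisson--Lie T-duality, and type II supergravities}, Comm. Math. Phys.
\textbf{375} (2020), 307--344.

\bibitem[ST]{ST} A. Sevrin and G. Theodoridis, \emph{$N=4$
superconformal coset theories}, Nuclear Phys. B \textbf{332} (1990),
380--390.

\bibitem[SSTV]{SSTV} P. Spindel, A. Sevrin, W. Troost and A. Van
Proeyen, \emph{Extended supersymmetric $\sigma$-models on group
manifolds I. The complex structures}, Nuclear Phys. B \textbf{308}
(1988), 662--698.

\bibitem[SU]{SU} J. Streets and Y. Ustinovskiy, \emph{Classification of
generalized K\"ahler--Ricci solitons on complex surfaces}, Comm. Pure
Appl. Math. \textbf{74} (2021).

\bibitem[Wit]{Wit} E. Witten, \emph{Instantons and the large $N=4$
algebra}, J. Phys. A \textbf{58} (2025).

\end{thebibliography}

\end{document}
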